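\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sll}{\mathfrak{sl}_2}
\newcommand{\Graphs}{\mathsf{Graphs}}
\newcommand{\sG}{{}^*\mathsf{Graphs}}
\newcommand{\CG}{\mathsf{CG}}
\newcommand{\TCG}{\mathsf{TCG}}
\newcommand{\Mo}{\mathsf{Mo}}
\newcommand{\FM}{\mathit{FM}}
\newcommand{\Conn}{\mathit{Conn}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\dP}{\mathsf{p}}
\newcommand{\dQ}{\mathsf{q}}
\newcommand{\dW}{\mathsf{w}}

\begin{document}
\title{Equivalence of formalities for Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

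\begin{abstract}
We extend the equivalence of Kontsevich's and Tamarkin's formality morphisms from the plane to every Riemann surface of finite type except the sphere. The associator that occurs is the $\sll$-splitting of the mixed Hodge structure on the fundamental groupoids of the configuration spaces. For the plane, this describes the Alekseev-Torossian associator by Hodge theory.
\end{abstract}
\maketitle

\section{Introduction}

\v Severa and Willwacher \cite{SW} proved that Kontsevich's and Tamarkin's formality morphisms for the little discs operad are homotopic, if the second is built from the Alekseev-Torossian associator $\Phi_{AT}$ \cite{AT}. We prove the corresponding theorem for Riemann surfaces, and we identify the associator with a third construction, which involves no graphs.

Let $S=\Sigma\setminus P$, where $P$ is finite and $\Sigma$ is either $\C$ or a compact connected Riemann surface of genus $g\geq1$. These are all the connected Riemann surfaces of finite type other than the sphere. Let $X_S(n)$ be the variety of $n$ distinct points of $S$ with a nonzero tangent vector at each. Let $M_\Sigma(n)$ be the Fulton-MacPherson compactification of the space of $n$ points with tangent directions, and let $M_S(n)$ be the fibre of $M_\Sigma(n\sqcup P)\to M_\Sigma(P)$ over $P$, with any choice of directions. The natural map $X_S(n)\to M_S(n)$ is a homotopy equivalence. The spaces $M_\C=\FM_2\rtimes S^1$ form the framed little discs operad, and $M_S$ is a right module over it. Coefficients are real.

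The first construction is Kontsevich's \cite{K2,LV}. It maps chains to an operad of graphs by integrating products of propagators. Framings were added in \cite{GS}, and Campos and Willwacher \cite{CW} extended the construction to manifolds. The differential of their graph complex depends on the \emph{partition function}, which records the integrals of graphs without external vertices. They computed it for the sphere. Campos, Idrissi and Willwacher \cite{CIW} showed that in every genus it can be made trivial by a gauge transformation. We use the propagator $d^cG$, where $G$ is the Arakelov Green function, or $\log|z-w|$ if $\Sigma=\C$.

The second construction is Tamarkin's \cite{Ta}, with framings added in \cite{Se}. It starts from an associator. An \emph{associator for $S$} is a collection of functors from the fundamental groupoids of $M_\C(n)$ and $M_S(n)$ to the groups $\exp\hat\ft_\C(n)$ and $\exp\hat\ft_S(n)$, which respect the operadic structures and induce isomorphisms on Malcev completions. The graded Lie algebras $\ft_S(n)$ are recalled in section \ref{sec:CG}. For compact $S$, restriction to parenthesized configurations gives the genus $g$ associators of Gonzalez \cite{Gz}. These have been constructed from the KZB connection \cite{Tn} and by gluing \cite{ET}.

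The third construction comes from Hodge theory. The completed vector space spanned by homotopy classes of paths between two points of $X_S(n)$ carries a mixed Hodge structure \cite{Mor,Ha1}. Its associated graded for the weight filtration is the completed enveloping algebra $U\ft_S(n)$. Cattani, Kaplan and Schmid \cite{CKS} found a canonical real splitting of the weight filtration of every real mixed Hodge structure, the \emph{$\sll$-splitting}. It respects tensor products, and so it gives a functor $Z_S$ from the fundamental groupoid of $X_S(n)$ to $\exp\hat\ft_S(n)$.

\begin{thm}\label{thm:main}
For every $S$ as above there is a module of $L_\infty$-algebras $\CG_S$ over the operad $\CG_\C$, depending only on the topological type of $S$, with the following properties.
\begin{enumerate}
\item\label{it:int} For compact $\Sigma$, every graph with at least one edge contributes zero to the partition function. For every $S$, the graph integrals define a quasi-isomorphism from the chains $C(M_S)$ to the completed Chevalley-Eilenberg complex $\Graphs_S=B(\CG_S)$.
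\item\label{it:coh} $H(\CG_S)\cong\ft_S$.
\item\label{it:conn} The integrals define a flat $\ft_S$-connection $A_S$ on $M_S$, compatible with the operad action. It is the only flat connection of the form \eqref{eq:A} below with $\Psi_0$ bounded.
\item\label{it:hodge} The holonomy of $A_S$ is $Z_S$. In particular, $Z_\C$ and $Z_S$ extend continuously to the compactifications and form an associator for $S$. The underlying Drinfeld associator is $\Phi_{AT}$.
\item\label{it:hmt} Kontsevich's morphism for the pair $(M_\C,M_S)$ is homotopic to Tamarkin's morphism for this associator.
\end{enumerate}
\end{thm}

The theorem of \cite{SW} is recovered by taking $S=\C$, forgetting the framings and omitting the identification with $Z_S$. The sphere has to be excluded. Its space of one framed point is $SO(3)$, so no map that factors through the fundamental groupoid can be a quasi-isomorphism. Already for the plane we obtain the following description, in which no regularization is needed.

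\begin{cor}\label{cor:AT}
$\Phi_{AT}$ is the limit, as $\epsilon\to0$, of the image of the path $[\epsilon,1-\epsilon]$ in $\C\setminus\{0,1\}$ under the $\sll$-splitting.
\end{cor}

The closest earlier result on $\Phi_{AT}$ is due to Rossi and Willwacher \cite{RW}. They join it to the Knizhnik-Zamolodchikov associator by a flow with coefficients $(t(1-t))^{2j}$. Goncharov \cite{Go} describes the real mixed Hodge structure on the fundamental group of a curve by tree integrals of the Green function along a ``twistor line''; see also \cite{Ka}. Our family of connections in section \ref{sec:family} is modelled on these two works, although it is derived differently. Lemma \ref{lem:split} relates flows of this shape to the $\sll$-splitting. Assertion \ref{it:coh} is essentially known \cite{Be,Fe}, and we include the proof for our version of the graph complex. The last step of assertion \ref{it:hmt} uses the homotopy constructed in \cite{SW}. We do not study degenerations of $S$, and in particular we do not compare $Z_S$ with the glued associators of \cite{ET}.

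Sections \ref{sec:graphs} and \ref{sec:CG} contain the algebra of graphs and assertion \ref{it:coh}. Assertions \ref{it:int} and \ref{it:conn} are proved in section \ref{sec:conn}, assertion \ref{it:hodge} in section \ref{sec:hodge}, and assertion \ref{it:hmt} in section \ref{sec:hmt}. The appendices treat the regularity of fibre integrals and two cohomology computations.

\section{The algebra of admissible graphs on a surface}\label{sec:graphs}

Let $H=H^\bullet(\Sigma)$. For compact $\Sigma$, let $\nu\in H$ be the volume class and $\Delta\in H\otimes H$ the class of the diagonal. For $\Sigma=\C$ put $\nu=0$ and $\Delta=0$.

We consider graphs with external vertices $1,\dots,n$ and unnumbered internal vertices. Edges are odd, so graphs with multiple edges vanish. Each vertex carries a monomial in the free graded commutative algebra on $H^{>0}$. Its factors are called \emph{decorations}, and they count towards the valence. A graph is \emph{admissible} if its internal vertices are at least $3$-valent and carry no loops, and each connected component contains an external vertex. The admissible graphs span $\sG_\Sigma(n)$. For a graph with $m$ edges, $k$ internal vertices and decorations of total degree $\delta$, the degree and the weight are
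\[
\deg=m-2k+\delta,\qquad \mathrm{wt}=2m-2k+\delta .
\]
The product glues graphs at the external vertices. We write $\omega_{ij}$ for an edge between external vertices and $\theta_i$ for a loop.

The differential has two parts, with the signs of Stokes' formula. The first contracts an edge that has an internal endpoint. The second replaces an edge by $-\Delta$, placed at its endpoints. In the result, an internal vertex without edges is replaced by the integral over $\Sigma$ of the product of its decorations. All other inadmissible graphs are set to zero.

The cocomposition at a nonempty set $C$ of external vertices is a sum over sets $T$ of internal vertices and over sets of edges with both ends in $C\cup T$. These vertices and edges form the \emph{inner} graph, which lies in $\sG_\C$. The \emph{outer} graph is obtained by collapsing $C\cup T$ to an external vertex $*$. This vertex receives the decorations of $C\cup T$, and the remaining edges within $C\cup T$ become loops at it.

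In this way $\sG_\C$ is a cooperad of differential graded commutative algebras (DGCAs) \cite{K2,LV,GS}, and $\sG_\Sigma$ is a comodule over it. For compact $\Sigma$ this is the comodule of \cite{CW,Fe} with trivial partition function, divided by the graphs with an internal vertex $y$ of valence at most $2$. These graphs form a subcomplex. Indeed, if $y$ has two edges then their contractions cancel, and if $y$ has one edge then contracting it cancels against cutting it. The cocomposition also preserves the presence of such a vertex.

A graph is \emph{internally connected} if it is a single $\omega_{ij}$, $\theta_i$ or decoration, or if it is a nonempty connected graph on internal vertices together with some edges to external vertices. These graphs generate $\sG_\Sigma(n)$ freely. A generator with internal vertices, $\ell$ internal cycles and $b\geq1$ edges to external vertices has weight $2(\ell+b-1)+\delta$. If $\ell+b=1$, it is a tree with a leaf that carries at least two decorations. Hence all generators have positive weight, and by trivalence there are finitely many of each weight. All the operations preserve the weight. Over $\C$ they preserve the finer \emph{bidegree}, defined as $(m-k,m-k)$ plus the Hodge type of the decorations.

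The small model \cite{Be,CIW} is
\[
\Mo_\Sigma(n)=H^{\otimes n}[\omega_{ij},\theta_i]\big/\big(\omega_{ij}\omega_{jk}+\omega_{jk}\omega_{ki}+\omega_{ki}\omega_{ij},\ (\gamma_i-\gamma_j)\omega_{ij}\big),
\]
where $\gamma\in H$, with $d\omega_{ij}=-\Delta_{ij}$ and $d\theta_i=(2g-2)\nu_i$. Multiplying the decorations and sending graphs with internal vertices to zero defines a surjective morphism of comodules $\pr\colon\sG_\Sigma\to\Mo_\Sigma$ \cite{LV,CW,Fe}.

For $S=\Sigma\setminus P$ we put
\[
\sG_S(n)=\sG_\Sigma(n\sqcup P)\otimes_{\sG_\Sigma(P)}\R,
\]
and we define $\Mo_S(n)$ in the same way. The following is proved in Appendix \ref{app:qiso}.

\begin{prop}\label{prop:pr}
The map $\pr\colon\sG_S(n)\to\Mo_S(n)$ is a quasi-isomorphism.
\end{prop}

\section{The $L_\infty$-algebra of connected graphs}\label{sec:CG}

The Lie algebra $\ft_\Sigma(n)$ has generators $t_{ij}=t_{ji}$ of weight $2$, for $1\leq i,j\leq n$, and generators $v_i$ of weight $1$, linear in $v\in H_1(\Sigma)$. The $t_{ii}$ are central, and for distinct indices
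\begin{gather*}
[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=[v_k,t_{ij}]=[v_i+v_j,t_{ij}]=0,\qquad [v_i,w_j]=\langle v,w\rangle t_{ij}.
\end{gather*}
Here $\langle\,,\rangle$ is minus the intersection form. For compact $\Sigma$ there is the further relation $\sum_a[x^a_i,y^a_i]+\sum_{j\neq i}t_{ij}=(g-1)t_{ii}$, where $x^a,y^a$ is a symplectic basis for $\langle\,,\rangle$. Operadic composition replaces an index by the sum over the inserted indices. We let $\ft_S(n)$ be the kernel of the surjection $\ft_\Sigma(n\sqcup P)\to\ft_\Sigma(P)$. A hat denotes completion by weight, and $C^\bullet$ denotes Chevalley-Eilenberg cochains on the graded dual.

Let $h$ be the sum over $i$ of the canonical elements of $H^1(\Sigma)\otimes H_1(\Sigma)$ placed at the point $i$. Then
\begin{equation}\label{eq:can}
h+\sum_{i<j}\omega_{ij}t_{ij}+\frac12\sum_i\theta_it_{ii}\in\Mo_\Sigma(n)\otimes\ft_\Sigma(n)
\end{equation}
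is a Maurer-Cartan element, and the resulting map $C^\bullet(\ft_\Sigma(n))\to\Mo_\Sigma(n)$ is a quasi-isomorphism. Without the $\theta_i$ and $t_{ii}$, this is the Koszul duality theorem of Kohno \cite{Ko} for $\Sigma=\C$ and of Bezrukavnikov \cite{Be} for $g\geq1$. Adjoining the $\theta_i$ to both sides preserves it.

Let $Q$ be the span of the internally connected graphs in $\sG_S(n)$, with the linear part $d_1$ of the differential. Its shifted graded dual is an $L_\infty$-algebra $\CG_S(n)$. The linear dual of $\sG_S(n)$ is $\Graphs_S(n)=B(\CG_S(n))$.

\begin{prop}\label{prop:coh}
The cohomology of $\CG_S(n)$ lies in degree $0$. It is isomorphic to $\ft_S(n)$, compatibly with the operadic structures.
\end{prop}
\begin{proof}
Let $P=\emptyset$. By Proposition \ref{prop:pr}, the map \eqref{eq:can} lifts along $\pr$ to a weight-preserving quasi-isomorphism $C^\bullet(\ft_\Sigma(n))\to\sG_\Sigma(n)$. Both algebras are free on generators of positive weight. By induction on the weight, the map is a quasi-isomorphism on generators. This gives $H(\CG_\Sigma(n))\cong\ft_\Sigma(n)$. The isomorphism matches the images of the dual of $\Mo_\Sigma(n)^1$ on the two sides, and these images generate. Hence it is unique, and it respects compositions, permutations, forgetful maps and bidegrees. For general $P$, use the long exact sequence of $\CG_S(n)\to\CG_\Sigma(n\sqcup P)\to\CG_\Sigma(P)$.
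\end{proof}

As in \cite{SW}, we truncate. Let $\sG^+_S(n)$ be the quotient of $\sG_S(n)$ by the dg ideal generated by $Q^{\leq0}$. It is free on $Q/(Q^{\leq0}+d_1Q^0)$, and we call the corresponding $L_\infty$-algebra $\TCG_S(n)$. The cocompositions descend to the quotient, because a monomial of positive weight and degree $\leq0$ has a factor in $Q^{\leq0}$. The $d_1$-closed generators of degree $1$ generate a subalgebra $C^\bullet(\ft_S(n))$. We obtain morphisms of comodules
\begin{equation}\label{eq:trunc}
\sG_S\longrightarrow\sG_S^+\longleftarrow C^\bullet(\ft_S).
\end{equation}
They are quasi-isomorphisms on generators by Proposition \ref{prop:coh}, and therefore quasi-isomorphisms. The map $\pr$ factors through $\sG_S^+$.

\section{The Alekseev-Torossian connection of a surface}\label{sec:conn}

\subsection{The propagator}
Put $d^c=\frac{i}{2\pi}(\bp-\p)$, so that $d^c\log|z|=d\operatorname{Arg}z/2\pi$. For $\Sigma=\C$ let $G(z,w)=\log|z-w|$. For compact $\Sigma$, represent $H^1$ by harmonic forms and $\nu$ by the Arakelov volume form $\mu$. Then $\Delta$ becomes a closed $(1,1)$-form on $\Sigma^2$, and the Green function \cite{Ar} is a symmetric solution of
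\[
dd^cG=\delta_{\mathrm{diagonal}}-\Delta .
\]
In a local coordinate, $G-\log|z-w|$ is smooth. The function $\int_yG(x,y)\mu(y)$ is killed by $dd^c$, so it is constant. For a tangent vector $v$ at $z$ put $\log\|v\|=\lim_{\epsilon\to0}(G(z,z+\epsilon v)-\log\epsilon)$.

The forms $\omega_{ij}=d^cG_{ij}$ and $\theta_i=d^c\log\|v_i\|$ are smooth on $M_\Sigma(n)$. If $i$ and $j$ lie in a cluster inserted at $*$, the operadic composition pulls them back to
\begin{equation}\label{eq:face}
\omega_{ij}^{\mathrm{inner}}+\theta_*,\qquad\theta_i^{\mathrm{inner}}+\theta_* .
\end{equation}
For any graph $\Gamma$, let $I(\Gamma)$ be the integral, over the positions of the internal vertices, of the product of the forms given by its edges and decorations. The integral converges absolutely, since the integrand is smooth on the compactified fibre. The only exception is $\Sigma=\C$, $n=1$, where the integrand on the fibre is zero by scale invariance if there are internal vertices.

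The forms $I(\Gamma)$ need not be smooth at the boundary. In Appendix \ref{app:tame} we show that they belong to a class of \emph{tame} forms. Tame forms are smooth for the smooth structure on $M_\Sigma(n)$ in which each boundary coordinate $x$ is replaced by $-1/\log x$. From now on, $\Omega(M_S(n))$ and the smooth singular chains $C(M_S(n))$ refer to this structure.

\subsection{A vanishing lemma}
The next two lemmas extend Kontsevich's vanishing lemma \cite[Lemma 6.6]{K1}, of which Khovanskii \cite{Kh} gave a second proof. As in those proofs, the point is that the complex structure provides a second Stokes formula.

\begin{lem}\label{lem:stokes}
Let $Y$ be a compact complex manifold and $m\geq1$. Let $G_1,\dots,G_m\colon Y\to[-\infty,\infty]$ be continuous functions which are finite almost everywhere and smooth where they are finite. Let $\beta$ be a smooth form. Then
\[
\int_Yd^cG_1\cdots d^cG_m\,\beta=(-1)^m\int_YG_1\,d^cG_2\cdots d^cG_m\,d^c\beta,
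\]
provided both integrals converge absolutely.
\end{lem}
\begin{proof}
Choose smooth functions $\chi_r$ with $0\leq\chi_r'\leq1$ which are the identity on $[-r,r]$ and constant near $\pm\infty$. The functions $\chi_r(G_e)$ are smooth on $Y$. The formula holds for them, because $d^c$ of a smooth form has integral zero. Now $d^c\chi_r(G_e)=\chi_r'(G_e)\,d^cG_e$ and $|\chi_r(G_1)|\leq|G_1|$. Let $r\to\infty$ and use dominated convergence.
\end{proof}

\begin{lem}\label{lem:vanish}
Let $\Gamma$ be a graph of degree $0$ with at least one edge, not necessarily admissible. Then $I(\Gamma)=0$.
\end{lem}
\begin{proof}
Fix the external points. We may assume that every edge has an internal endpoint and that only internal vertices are decorated, since otherwise the integrand vanishes on the fibre. For compact $\Sigma$, apply Lemma \ref{lem:stokes} to $Y=\Sigma^k$, with $\beta$ the product of the decorations. Harmonic forms and $\mu$ are $d^c$-closed, so the right hand side is zero. For $\Sigma=\C$, take for $Y$ a smooth modification of $(\mathbb P^1)^k$ on which all the differences $z_u-z_v$ are morphisms to $\mathbb P^1$.
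\end{proof}

\begin{prop}\label{prop:I}
The map $I\colon\sG_S(n)\to\Omega(M_S(n))$ is a quasi-isomorphism of DGCAs. It is compatible with the operadic structures and factors through $\sG_S^+(n)$.
\end{prop}
\begin{proof}
Let $P=\emptyset$. For $\Sigma=\C$, it is known that $I$ vanishes on inadmissible graphs and is a morphism of DGCAs on the interior \cite{K2,LV}. We check this for compact $\Sigma$.

A component without external vertices contributes zero if it has an edge, by Lemma \ref{lem:vanish}. Otherwise it contributes the integral of its decorations. Next let $y$ be an internal vertex of valence at most $2$ which has an edge, and integrate over $y$ first. If $y$ is univalent, the result is zero for degree reasons. If $y$ has a second edge or a decoration of degree $1$, it is zero by Lemma \ref{lem:vanish}. If $y$ is decorated by $\nu$, it is $d^c\int_yG(x,y)\mu(y)=0$. So $I$ respects our rules for inadmissible graphs. It is multiplicative by Fubini's theorem.

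Apply Stokes' formula to the fibres over the interior of $M_\Sigma(n)$. The equation $d\omega_{ij}=-\Delta_{ij}$ gives the cutting of edges. The faces where two points collide give the contractions. On a face where $r\geq3$ points collide, \eqref{eq:face} reduces the integral over the cluster to integrals of products of $2r-3$ angle forms over $\FM_2(r)$. These vanish by \cite[Lemma 6.6]{K1}. Hence $dI=Id$.

For either kind of $\Sigma$, Lemma \ref{lem:push} shows that the restriction of $I(\Gamma)$ to the face where $C$ collides is the sum, over $T$, of the fibre integrals over the faces where $C\cup T$ collides. By \eqref{eq:face} this is $I\otimes I$ applied to the cocomposition. Compositions with an element of $M_\C(1)$ are rotations, for which compatibility follows directly from \eqref{eq:face}. Lemma \ref{lem:vanish} shows that $I$ kills $Q^{\leq0}$.

For general $P$, restrict to the fibre $M_S(n)$. A generator of $\sG_\Sigma(P)$ restricts to its value at a point of $M_\Sigma(P)$, which is zero by Lemma \ref{lem:vanish}. So $I$ descends to $\sG_S(n)$. It is a quasi-isomorphism by Appendix \ref{app:qiso}.
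\end{proof}

Integration over chains now gives a quasi-isomorphism $C(M_S)\to\Graphs_S$. Together with Lemma \ref{lem:vanish}, this proves assertion \ref{it:int}.

\subsection{The connection and its potential}
The composite $C^\bullet(\ft_S)\to\sG^+_S\to\Omega(M_S)$ is a flat connection $A_S$, compatible with the operad action and with forgetting points. It is a quasi-isomorphism from a minimal algebra generated in degree $1$. By Sullivan's theorem \cite{Su}, the holonomy therefore identifies the real Malcev completion of the fundamental group with $\exp\hat\ft_S(n)$. On $\FM_2\subset M_\C$ it is the connection of \cite[\S4]{SW}. Thus the holonomies of $A_\C$ and $A_S$ form an associator for $S$ lying over $\Phi_{AT}$.

\begin{lem}\label{lem:pot}
Let $\Gamma\in\sG_\Sigma(n)$ be a generator of degree $1$ with an internal vertex. Then $I(\Gamma)=d^c\Psi_\Gamma$ for a tame function $\Psi_\Gamma$ on $M_\Sigma(n)$.
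\end{lem}
\begin{proof}
Define $\Psi_\Gamma$ by the same integral as $I(\Gamma)$, with the first factor $d^cG_e$ replaced by $G_e$. Apply Lemma \ref{lem:stokes} on $\Sigma^{n+k}$, or on a modification of $(\mathbb P^1)^{n+k}$ as above. Take for $\beta$ the product of the decorations and a compactly supported test form on the configuration space of the external points. We get $I(\Gamma)=d^c\Psi_\Gamma$ as currents. So $\Psi_\Gamma$ is smooth in the interior.

Near a corner there are holomorphic coordinates $x_Ce^{i\varphi_C}$ and $w$. Here $C$ runs through a nested family of clusters, the $x_C$ are boundary coordinates, and $\p/\p\varphi_C$ rotates the cluster $C$. The derivatives of $\Psi_\Gamma$ along $x_C\p/\p x_C$, $\p/\p\varphi_C$ and the $w$-directions are constant multiples of coefficients of $I(\Gamma)$, so they are tame. It remains to show that
\[
x_C\,\p\Psi_\Gamma/\p x_C=2\pi\,I(\Gamma)(\p/\p\varphi_C)
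\]
vanishes at $x_C=0$. It is then $O(x_C^\epsilon)$, and so $\Psi_\Gamma$ is H\"older continuous.

On this face, $I(\Gamma)(\p/\p\varphi_C)$ is a sum of products of two functions. The first is $I(\Gamma^{\mathrm{outer}})$ and the second is $\frac1{2\pi}\sum_e\pm I(\Gamma^{\mathrm{inner}}\setminus e)$. One of the two graphs has an internal vertex, and the corresponding function vanishes by Lemma \ref{lem:vanish}. For $\Sigma=\C$, the same computation for the rotation of all the points shows that $\Psi_\Gamma$ is scale invariant. It is translation invariant because $I(\Gamma)$ vanishes on translations, so it descends to $M_\C(n)$.
\end{proof}

Represent the generators of $C^\bullet(\ft_S(n))$ by combinations of graphs. The terms without internal vertices are given by \eqref{eq:can}, and the others by Lemma \ref{lem:pot}. On $X_S(n)$ we obtain
\begin{equation}\label{eq:A}
A_S=h+d^c(\Psi_\sing+\Psi_0),\qquad\Psi_\sing=\sum_{i<j}G_{ij}t_{ij}+\frac12\sum_{i=1}^n\log\|v_i\|\,t_{ii}.
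\end{equation}
The first sum is over pairs in $n\sqcup P$ that are not contained in $P$. The function $\Psi_0$ has weights $\geq2$. Each of its components is tame, and hence bounded.

Suppose that two flat connections have this form with $\Psi_0$ bounded in each weight. In the lowest weight in which they differ, flatness says that the difference of the two functions $\Psi_0$ is pluriharmonic. A bounded pluriharmonic function on $X_S(n)$ extends to a smooth compactification, so it is constant. Hence the connections agree. This proves assertion \ref{it:conn}.

\section{Holonomy and the $\sll$-splitting}\label{sec:hodge}

\subsection{A criterion for the $\sll$-splitting}
We use two properties of the $\sll$-splitting, for which we refer to \cite[\S2]{BP}. First, it is functorial and compatible with tensor products and duals. It is the obvious splitting for structures that are split over $\R$.

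Second, let $(N;F,W)$ be an admissible nilpotent orbit whose limit mixed Hodge structure is split over $\R$, with weight grading $Y'$. Then, by a theorem of Deligne, the $\sll$-splitting of $(e^{iN}F,W)$ is the unique grading $Y$ of $W$ with the following properties. It commutes with $Y'$. The component $N_0$ of $N$ of $Y$-degree zero belongs to an $\sll$-triple $(N_0,Y'-Y,N_0^+)$. Finally, $[N_0^+,N-N_0]=0$.

\begin{lem}\label{lem:split}
Let $V$ be a split real mixed Hodge structure, with filtrations $W$ and $F_0$. For $p,q\geq1$ let $E_{pq}$ be endomorphisms of $V_\C$ of type $(-p,-q)$ with $\overline{E_{pq}}=-E_{qp}$. Define $\sigma_s\in GL(V_\C)$ by
\begin{equation}\label{eq:flow}
\sigma_s^{-1}\p_s\sigma_s=\sum_{p,q\geq1}s^{p-1}(1-s)^{q-1}E_{pq},\qquad\sigma_{1/2}=1 .
\end{equation}
Then the $\sll$-splitting of $(\sigma_0F_0,W)$ is the given weight grading of $V$.
\end{lem}
\begin{proof}
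We first treat a universal example. Let $\mathbb H=\R e\oplus\R f$ be the standard $SL_2$-orbit of weight $-1$. Thus $N_0e=f$ and $N_0f=0$, and $e,f$ have types $(0,0),(-1,-1)$ in the limit. Let $\mathcal T$ be the tensor algebra on $\bigoplus_{k\geq2}\mathrm{Sym}^{k-2}(\mathbb H)(1)$, modulo all sufficiently negative weights. Its $k$-th generating summand has weight $-k$. Let $F$ be the limit Hodge filtration and put
\[
N=N_0+\sum_{k\geq2}e^{k-2},
\]
where $N_0$ acts as a derivation and the other terms act by left multiplication.

Each term has type $(-1,-1)$ for the split limit structure, and $N$ induces $N_0$ on $\mathrm{Gr}^W$. So $(N;F,W)$ is an admissible nilpotent orbit with split limit. The raising operator kills every $e^{k-2}$. By Deligne's theorem, the $\sll$-splitting of $(e^{iN}F,W)$ is the given weight grading of $\mathcal T$.

Put $F_0=e^{iN_0}F$ and $u=e+if$. For $F_0$, the vectors $u$ and $\bar u$ have types $(0,-1)$ and $(-1,0)$. With $r=1-2s$ put $\sigma_s=e^{irN}e^{-irN_0}$. Then $\sigma_0F_0=e^{iN}F$, and
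\[
\sigma_s^{-1}\p_s\sigma_s=-2i\sum_k(e+irf)^{k-2}=-2i\sum_k\big(s\bar u+(1-s)u\big)^{k-2}.
\]
This is \eqref{eq:flow} with $E^{\mathcal T}_{pq}=-2i\binom{p+q-2}{p-1}\bar u^{p-1}u^{q-1}$. So the lemma holds for $\mathcal T$.

The $E^{\mathcal T}_{pq}$ are free generators of the tensor algebra. Hence $E^{\mathcal T}_{pq}\mapsto E_{pq}$ defines a real, bigraded action of $\mathcal T$ on $V$. The action map
\[
(\mathcal T,\sigma_0F_0)\otimes(V,F_0)\to(V,\sigma_0F_0)
\]
is a surjective morphism of mixed Hodge structures, and it preserves the given gradings. The lemma follows by functoriality.
\end{proof}

\subsection{A family of flat connections}\label{sec:family}
Let $P=\emptyset$, and write $L=\ft_\Sigma(n)\otimes\C$, $A=A_\Sigma$ and $\Psi=\Psi_\sing+\Psi_0$. Decompose $A=A'+A''$ and $h=h'+h''$ into forms of types $(1,0)$ and $(0,1)$. The Lie algebra $L$ is bigraded. The values of $h'$, the values of $h''$ and the $t_{ij}$ have bidegrees $(1,0)$, $(0,1)$ and $(1,1)$ respectively. Let $\dP,\dQ$ be the two grading derivations, and let $\dW=\dP+\dQ$.

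A generator of bidegree $(p,0)$ or $(0,q)$ with an internal vertex is a tree with a leaf that carries two $1$-forms of the same type. Its integral vanishes. We may therefore assume that $\Psi$ has only components with $p,q\geq1$. Put $\xi=\frac{i}{4\pi}(\dW-1)\Psi$. Formula \eqref{eq:A} and flatness give
\begin{gather}
2\p\xi=-(\dW-1)A',\qquad2\bp\xi=(\dW-1)A'',\label{eq:xi}\\
\p A'=\bp A''=[A',A']=[A'',A'']=0,\qquad\bp A'=\p A''=-\tfrac12[A',A''].\label{eq:types}
\end{gather}

\begin{lem}\label{lem:D}
There is a derivation $D$ of $\hat L$ with $\bar D=-D$, all of whose components have bidegree $(p,q)$ with $p,q\geq1$, such that
\begin{equation}\label{eq:D}
DA'=(\dP-1)A'-[A',\xi],\qquad DA''=(1-\dQ)A''-[A'',\xi].
\end{equation}
\end{lem}
\begin{proof}
Call the right hand sides $R'$ and $R''$. Put $R=R'+R''$ and $d_A=d+[A,\cdot\,]$. We first establish three properties of $R$.

\emph{$R$ is $d_A$-closed.} By \eqref{eq:xi},
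\[
R+d_A\xi=\tfrac12(\dP-\dQ)A-\tfrac12(A'-A'').
\]
The first term is $d_A$-closed because $\dP-\dQ$ is a derivation, and the second by \eqref{eq:types}.

\emph{$R$ is $d^c$-closed.} We have $\p R'=-\frac12[A',(\dW-1)A']$. This vanishes, as one sees by applying $\dW$ to $[A',A']=0$. Likewise $\bp R''=0$. Finally
\[
\bp R'-\p R''=-\tfrac12(\dW-2)[A',A'']+\tfrac12[A',(\dW-1)A'']+\tfrac12[(\dW-1)A',A'']=0 .
\]

\emph{$R$ is tame on $M_\Sigma(n)$.} The terms $h$ and $\Psi_\sing$ drop out of $(\dP-1)A'$ and $(1-\dQ)A''$. What remains is a combination of the tame forms $d\Psi_\Gamma$ and $d^c\Psi_\Gamma$. Near a corner, $\xi$ is the sum of a tame function, a central term, and $\frac{i}{4\pi}\sum_C(\log x_C)t_C$, where $t_C=\sum_{i<j\in C}t_{ij}$. On the face $x_C=0$, the form $A$ takes values in the image of the operadic composition, which commutes with $t_C$. So $[A,t_C]$ vanishes on this face, and $(\log x_C)[A,t_C]$ is tame.

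The map $C^\bullet(L;\hat L)\to(\Omega(M_\Sigma(n))\mathbin{\hat\otimes}\hat L,d_A)$ defined by $A$ is a quasi-isomorphism, as one sees by filtering the coefficients by weight. Hence $R=DA+d_A\zeta$ for a derivation $D$ and a function $\zeta$ on $M_\Sigma(n)$. Applying $d^c$ gives $d^cd\zeta=[A,d^c\zeta]$. By induction on the weight, each component of $\zeta$ is bounded and pluriharmonic, hence constant. We absorb the resulting inner derivation into $D$ and obtain \eqref{eq:D}. Since $\bar R=-R$, we may replace $D$ by $(D-\bar D)/2$.

Let $D_{pq}$ be the lexicographically lowest nonzero component of $D$, and suppose $p\leq0$. Write $D_p$ for the part of $D$ of $\dP$-degree $p$, and $A'_1$ for the part of $A'$ of $\dP$-degree $1$. The forms $R'$ and $R''$ have $\dP$-degrees at least $2$ and $1$ respectively. So \eqref{eq:D} gives $D_pA'_1=0$ and $D_ph''=0$. The term of lowest $\dQ$-degree in the first equation is $D_{pq}h'=0$. The integrals of $A_1'$ over small loops around $z_i=z_j$ and $v_i=0$ tend to $t_{ij}/2$ and $t_{ii}/4$, so $D_p$ also kills these elements. Thus $D_{pq}$ kills all the generators of $L$, which is a contradiction. So all components have $p\geq1$, and by conjugation $q\geq1$.
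\end{proof}

Let $V$ be the quotient of $U\ft_\Sigma(n)$ by all weights above some bound. We give it the split mixed Hodge structure $(F_0,W)$ in which bidegree $(p,q)$ has type $(-p,-q)$. Elements of $L$ act on $V_\C$ by left multiplication, and $D$ acts as a derivation. With $\rho_s=(2s)^{\dP}(2-2s)^{\dQ}$, put
\[
A^s=\rho_s\Big(\frac{A'}{2s}+\frac{A''}{2-2s}\Big),\qquad\nabla^s=d+A^s,\qquad E^s=\frac{\rho_s(\xi-D)\rho_s^{-1}}{s(1-s)} .
\]
These are polynomial in $s$. We have $A^{1/2}=A$, and at each point of $X_\Sigma(n)$ the operator $E^s$ has the form of the right hand side of \eqref{eq:flow}. Moreover
\begin{equation}\label{eq:gauge}
\p_s\nabla^s=[\nabla^s,E^s].
\end{equation}
Indeed, after undoing $\rho_s$ and using \eqref{eq:xi} and \eqref{eq:D}, both sides become
\[
\frac{(1-s)(\dP-1)-s\dQ}{2s^2(1-s)}\,A'+\frac{(1-s)\dP-s(\dQ-1)}{2s(1-s)^2}\,A''.
\]
Define $\sigma_s$ pointwise by $\sigma_s^{-1}\p_s\sigma_s=E^s$ and $\sigma_{1/2}=1$. Then \eqref{eq:gauge} gives $\sigma_s\nabla^s\sigma_s^{-1}=d+A$. At $s=0$ we have
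\begin{equation}\label{eq:A0}
A^0=h''+2^{\dQ}A'_1 .
\end{equation}
For $\Sigma=\C$ this is the framed Knizhnik-Zamolodchikov connection.

\subsection{The proof of assertion \ref{it:hodge}}
We use the theorem of Hain and Zucker \cite{HZ}; for real coefficients see also \cite[\S13]{Ha2}. Consider a graded-polarizable real variation of mixed Hodge structure on a smooth variety, with constant weight graded quotients. Suppose that its Hodge bundles extend to subbundles of the canonical extension, inducing the constant filtration on $\mathrm{Gr}^W$. Suppose also that the logarithms of the local monodromies at infinity lower $W$ by $2$. Then parallel transport, as a map from the completed path space to $\mathrm{Hom}(V_x,V_y)$, is a morphism of mixed Hodge structures.

Let $P=\emptyset$. Take the trivial bundle with fibre $V$ on $X_\Sigma(n)$, with the real flat connection $d+A$ and the filtrations $W$ and $\sigma_0F_0$. Each fibre is a mixed Hodge structure, because $\sigma_0$ is the identity on $\mathrm{Gr}^W$. The remaining hypotheses do not involve the real structure, so we may check them for $(\nabla^0,F_0)$.

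By \eqref{eq:A0}, the $(0,1)$-part of $\nabla^0$ preserves $F_0$, and the $(1,0)$-part lowers it by one step. So $F_0$ is holomorphic and satisfies Griffiths transversality. For $\Sigma=\C$ the conditions at infinity are clear, since $A^0$ is a logarithmic form with constant coefficients of weight $2$.

For compact $\Sigma$, compactify $X_\Sigma(n)$ by the complex Fulton-MacPherson space, with the tangent lines completed to projective lines. The form $h$ extends smoothly. So $\bp+h''$ defines a holomorphic structure on the trivial bundle over the compactification, and $F_0$ and $W$ consist of holomorphic subbundles. The form $A^0-h$ has type $(1,0)$ and weights $\geq2$. By \eqref{eq:A} and Lemma \ref{lem:pot}, its coefficients in a local frame of logarithmic forms are bounded. In a holomorphic frame, the connection form of $\nabla^0$ is holomorphic on $X_\Sigma(n)$. It therefore has logarithmic poles, with residues that lower $W$ by $2$. This bundle is thus the canonical extension, and all the hypotheses hold.

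By Lemma \ref{lem:split}, the $\sll$-splitting of every fibre is the weight grading of $V$. Parallel transport along a path $\gamma$ is left multiplication by the inverse of the holonomy $\sum_k\int_\gamma A\cdots A$. Apply it to $1\in V$ and use the functoriality of the splitting. As the truncation was arbitrary, the holonomy maps the part of weight $-k$ of the path space, for its $\sll$-splitting, into the part of weight $k$ of $U\ft_\Sigma(n)$.

The holonomy is bijective by section \ref{sec:conn}. It induces the standard identification on $\mathrm{Gr}^W$: by \eqref{eq:A}, a loop of the point $i$ has its homology class as leading term, a small loop of $i$ around $j$ has leading term $t_{ij}$, and a full turn of $v_i$ has leading term $t_{ii}/2$. Hence the holonomy is $Z_\Sigma$.

For general $P$, the inclusion $X_S(n)\subset X_\Sigma(n\sqcup P)$ is algebraic, and $A_S$ is the restriction of $A_\Sigma$. Since $U\ft_S(n)$ is a graded subalgebra of $U\ft_\Sigma(n\sqcup P)$, the assertion for $S$ follows by functoriality.

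Finally, the holonomy is continuous on the compactification. Applying this to the configurations $(0,z,1)$, with $z$ running from $\epsilon$ to $1-\epsilon$, gives Corollary \ref{cor:AT}.\hfill\qed

\section{A homotopy between the formality morphisms}\label{sec:hmt}

Each of the diagrams below is taken for $\C$ and for $S$ together. It is then a diagram of pairs consisting of a dg operad and a right module, in arities $n\geq1$. Two zig-zags are called homotopic if they agree after quasi-isomorphisms of such pairs are inverted.

\subsection{The two morphisms}
Kontsevich's morphism is the zig-zag
\begin{equation}\label{eq:Kz}
C(M_S)\longrightarrow\Graphs_S\longleftarrow\Mo_S^*,
\end{equation}
whose arrows are dual to $I$ and $\pr$. Tamarkin's morphism is
\begin{equation}\label{eq:Tz}
C(M_S)\longrightarrow C\mathcal N\pi(M_S)\longrightarrow B(U\ft_S)\longleftarrow\Mo_S^* .
\end{equation}
Here $\mathcal N\pi$ is the nerve of the fundamental groupoid, and $B(U\ft_S)$ is the completed normalized bar construction. The middle arrow applies $Z_S$ to each path. The right arrow is given by \eqref{eq:can}, followed by antisymmetrization $B(\ft_S)\to B(U\ft_S)$. For $S=\C$, the operad $\Mo_S^*$ is the homology of the framed little discs operad.

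\subsection{The proof of assertion \ref{it:hmt}}
Let $\mathfrak g$ be a positively graded Lie algebra with finite-dimensional components. Let $\Conn(\mathfrak g)$ be the simplicial set of smooth flat $\hat{\mathfrak g}$-connections on simplices. There are two monoidal maps
\[
K,T\colon C\Conn(\mathfrak g)\to B(U\mathfrak g).
\]
On a $k$-simplex with connection $a$, the map $K$ gives $\int a^{\otimes k}$, and $T$ gives the tensor product of the holonomies along the $k$ consecutive edges.

For piecewise semi-algebraic connections, \v Severa and Willwacher \cite[\S7.2]{SW} construct a natural monoidal map to the path object of $B(U\mathfrak g)$-valued forms on $[0,1]$, which restricts to $K$ and $T$ at the two endpoints. In particular, $K$ and $T$ are homotopic on the simplicial subset of polynomial connections.

The inclusion of this subset in $\Conn(\mathfrak g)$ is a weak equivalence. Indeed, a flat connection on a simplex is $f^{-1}df$ for a map $f$ to $\exp\hat{\mathfrak g}$, which is polynomial in each weight if the connection is. So both simplicial sets are quotients of contractible simplicial sets of such maps, by the free action of the constant maps. Consequently $K$ and $T$ are homotopic as morphisms of pairs $C\Conn(\ft_S)\to B(U\ft_S)$.

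Dualizing \eqref{eq:trunc} and antisymmetrizing gives quasi-isomorphisms
\[
\Graphs_S\longleftarrow B(\TCG_S)\longrightarrow B(\ft_S)\longrightarrow B(U\ft_S).
\]
Both $I$ and $\pr$ factor through $\sG^+_S$, so both arrows of \eqref{eq:Kz} factor through $B(\TCG_S)$. Follow them to the right. The arrow from $\Mo_S^*$ becomes the right arrow of \eqref{eq:Tz}. The arrow from $C(M_S)$ becomes $K\circ a$, where $a\colon C(M_S)\to C\Conn(\ft_S)$ pulls $A_S$ back to simplices. By assertion \ref{it:hodge}, the composite of the first two arrows of \eqref{eq:Tz} is $T\circ a$. Since $K$ and $T$ are homotopic, so are \eqref{eq:Kz} and \eqref{eq:Tz}.\hfill\qed

\appendix

\section{Fibre integration of tame forms}\label{app:tame}

Consider a chart on a manifold with corners, with coordinates $x_i\geq0$ and $y_j\in\R$. A function $f$ is \emph{tame} if it is smooth in the interior, and if $f$ and all its iterated derivatives along the fields $x_i\p_{x_i}$ and $\p_{y_j}$ extend to locally H\"older continuous functions. Then $x_i\p_{x_i}f$ vanishes at $x_i=0$, since $f$ is bounded. A form is \emph{tame} if it equals $\sum f_{IJ}\,d\log x_I\,dy_J$, where each $f_{IJ}$ is tame and vanishes at $x_i=0$ for all $i\in I$.

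These notions do not depend on the chart. Tame forms are a DGCA which contains the smooth forms and restricts to faces. A tame function that vanishes at $x_i=0$ is $O(x_i^\epsilon)$, together with its derivatives along the above fields, so it remains tame after multiplication by $\log x_i$.

Put $s_i=-1/\log x_i$. Then $\p_{s_i}=(\log x_i)^2x_i\p_{x_i}$ and $d\log x_i=(\log x_i)^2ds_i$. It follows that tame forms are smooth in the coordinates $(s_i,y_j)$. A change of boundary coordinate $x\mapsto ux$, with $u>0$ smooth, becomes $s\mapsto s/(1-s\log u)$. So these coordinates define a smooth structure. The operadic compositions are smooth for it, because they pull each boundary coordinate back to a boundary coordinate or to zero.

The next lemma is an elementary case of Melrose's push-forward theorem \cite{Me}. We apply it to compactified configuration spaces in which the internal points are unframed, forgetting these points one at a time.

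\begin{lem}\label{lem:push}
Let $\pi$ forget an unframed point $y$, leaving at least two points if $\Sigma=\C$. If $\beta$ is tame, then so is $\pi_*\beta$. Its restriction to the face where $C$ collides is the sum of the fibre integrals of $\beta$ over the faces where $C$ and $C\cup\{y\}$ collide.
\end{lem}
\begin{proof}
Use a partition of unity and the usual charts, in which each cluster is normalized by two of its points. We avoid using $y$ for this whenever possible. If the chart contains no pair of clusters $C$, $C\cup\{y\}$, then $\pi$ is a coordinate projection, and we differentiate under the integral sign. Otherwise $\pi$ has the form
\[
(x',x'',\varphi,w)\mapsto(x=x'x'',w),
\]
where $x',x''\in[0,1)$ are the boundary coordinates of these two clusters and $\varphi$ is an angle. After integrating over $\varphi$, write
\[
\beta=f_0+d\log x'\,f_1+d\log x''\,f_2+d\log x'\,d\log x''\,f_{12}.
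\]
The $f$'s are forms in $w$, which we extend by zero outside the chart. Up to orientation,
\[
\pi_*\beta=\int(f_1-f_2)\frac{dx'}{x'}+d\log x\int f_{12}\frac{dx'}{x'},
\]
where the integrands are evaluated at $(x',x/x',w)$.

The form $f_1$ vanishes at $x'=0$. If $(x,w)$ moves by a distance $\eta$, then $f_1(x',x/x',w)$ changes by at most a constant times $\min(x',\eta/x')^\epsilon$. Its integral therefore changes by $O(\eta^{\epsilon/2})$. The same estimate applies to the derivatives, since $x\p_x$ acts under the integral as $x''\p_{x''}$. So the integral of $f_1$ is tame, and at $x=0$ it is the fibre integral over $x''=0$. The term $f_2$ is symmetric to this and gives the fibre integral over $x'=0$. The integral of $f_{12}$ is tame by the same estimate, and it vanishes at $x=0$ because $f_{12}$ vanishes on both faces.
\end{proof}

\section{The maps $\pr$ and $I$ are quasi-isomorphisms}\label{app:qiso}

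We adapt the induction of \cite{LV,CW}. Let $\mathcal G(n)\subset\sG_S(n)$ be spanned by the graphs without loops, so that $\mathcal G(0)=\R$. Adjoining the $\theta_i$ corresponds to passing to circle bundles with connection forms $\theta_i$. By the Gysin sequence, it suffices to treat $\mathcal G(n)$, the unframed part $\Mo'_S(n)$ of $\Mo_S(n)$, and the configuration space $\mathrm{Conf}_n(S)$.

Let $\mathcal F_n$ be the direct sum of $H$, placed at the vertex $n$, and the span of the $\omega_{jn}$ with $j<n$ or $j\in P$. Then $\mathcal G(n-1)\otimes\mathcal F_n$ is a subcomplex of $\mathcal G(n)$. We claim that the quotient is acyclic.

The quotient is $U_1\oplus U_2$. In $U_1$ the vertex $n$ is univalent and joined to an internal vertex. In $U_2$ it has valence at least $2$. Filter by the number of edges, not counting the edge at $n$ for graphs in $U_1$. The only part of the differential that preserves this number is the contraction of that edge, which maps $U_1$ to $U_2$. It is an isomorphism: its inverse moves all the edges and decorations at $n$ to a new internal vertex joined to $n$. Each weight is finite-dimensional, so the claim follows.

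By the standard basis of the small model \cite{Be}, $\Mo'_S(n)=\Mo'_S(n-1)\otimes\mathcal F_n$. Filtering by $H\subset\mathcal F_n$, we see by induction on $n$ that $\pr$ is a quasi-isomorphism.

For $I$, consider the maps
\[
\mathcal G(n-1)\otimes\mathcal F_n\to\Omega(\mathrm{Conf}_{n-1}(S))\otimes\mathcal F_n\to\Omega(\mathrm{Conf}_n(S)).
\]
The first is a quasi-isomorphism by the same induction. Over a point of $\mathrm{Conf}_{n-1}(S)$, the second becomes the map from $\mathcal F_n$, with $d\omega_{jn}=-\nu$, to the forms on $S$ minus $n-1$ points. This is a quasi-isomorphism, because $\omega_{jn}$ has residue $1$ at the point $j$ and no other singularity in $\Sigma$. Hence the second map is a quasi-isomorphism over contractible open subsets of the base, and globally by Mayer-Vietoris.\hfill\qed

\end{document}
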